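\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Pro}[Def]{Proposition}
\newtheorem{Cor}[Def]{Corollary}
\newtheorem{Exa}[Def]{Example}

\def\IC{\mathbb{C}}
\def\IR{\mathbb{R}}
\def\IP{\mathbb{P}}
\def\IT{\mathbb{T}}
\def\K{\mathcal{K}}
\def\H{\mathcal{H}}
\def\E{\mathcal{E}}
\def\L{\mathcal{L}}
\def\O{\mathcal{O}}
\def\X{\mathsf{X}}
\def\Ind{\operatorname{Ind}}
\def\Sym{\operatorname{Sym}}
\def\Aut{\operatorname{Aut}}
\def\PGL{\mathrm{PGL}}

\title{The Baum--Connes conjecture and $K$-amenability for groups acting on CAT(0) cube complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be a countable group acting on a CAT(0) cube complex, of any dimension and not necessarily locally finite. We show that $\Gamma$ satisfies the Baum--Connes conjecture with coefficients, or is $K$-amenable, as soon as the stabilizers of the cubes have that property. This extends the theorems of M.~Pimsner, H.~Oyono-Oyono and J.-L.~Tu on trees. It follows that both properties hold for all countable groups of interval exchange transformations, for all countable groups of piecewise linear or piecewise projective homeomorphisms of the circle, and for all automata groups of polynomial activity. For subgroups of the plane Cremona group, the conjecture is reduced to subgroups of $\PGL_3$.
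\end{abstract}

\section{Introduction}

Let $\Gamma$ be a countable group and $B$ a separable $\Gamma$-$C^*$-algebra. The $K$-theory of the reduced crossed product is usually approached through the quotient map and the assembly map
$$\lambda_{\Gamma,B}:B\rtimes_{\max}\Gamma\to B\rtimes_r\Gamma,\qquad \mu_{\Gamma,B}:K^{\mathrm{top}}_*(\Gamma;B)\to K_*(B\rtimes_r\Gamma).$$
Following J.~Cuntz \cite{Cuntz83}, $\Gamma$ is {\em $K$-amenable} if every $\lambda_{\Gamma,B}$ is a $KK$-equivalence. The {\em Baum--Connes conjecture with coefficients} asks that every $\mu_{\Gamma,B}$ be an isomorphism. Both follow from the {\em strong Baum--Connes conjecture} ``$\gamma=1$'', which N.~Higson and G.~Kasparov \cite{HK} proved for a-T-menable groups. Neither holds for all groups. Infinite groups with property (T) are not $K$-amenable, the conjecture with coefficients fails \cite{HLS}, and recent preprints \cite{OA} give counterexamples with $B=\IC$.

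For groups acting on trees, the picture is complete. After the work of P.~Julg and A.~Valette \cite{JV}, M.~Pimsner \cite{Pimsner} showed that $K$-amenability passes from the stabilizers to the whole group. H.~Oyono-Oyono \cite{Oyono} and J.-L.~Tu \cite{Tu} proved the corresponding results for the Baum--Connes conjecture.

CAT(0) cube complexes are the higher-dimensional analogues of trees, and one would like the same theorems for them. The results we know of require some form of properness. A group with a metrically proper action on such a complex is a-T-menable \cite{NR}. For proper actions on complexes of bounded geometry, there are direct proofs by J.~Brodzki, E.~Guentner, N.~Higson and S.~Nishikawa \cite{BGH,BGHN}. Recently, L.~Guo, H.~Wang and X.~Yao \cite{GWY} treated Hecke pairs $(\Gamma,\Lambda)$ for which the locally finite space $\Gamma/\Lambda$ embeds coarsely and equivariantly into Hilbert space. However, many groups come with a natural action on an infinite-dimensional, locally infinite complex, with infinite stabilizers that are not commensurable to one another.

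Coarse geometry suggests how to proceed. L.~Guo, Z.~Luo, Q.~Wang and Y.~Zhang \cite{GLWZ}, building on \cite{Yu,SW,DWY}, compared the maximal and reduced Roe algebras of a space with a non-proper map to Hilbert space whose fibres have property A. They twist both algebras by coefficients coming from the Hilbert space. The twisted algebras can be cut into pieces that see only the fibres, and Bott periodicity exhibits the original $K$-theory as a retract of the twisted one. The orbit map of an action on a CAT(0) cube complex is also a non-proper map to Hilbert space. We shall carry their scheme over to this setting.

\begin{Def}
Let $\Gamma$ act by automorphisms on a CAT(0) cube complex. A subgroup of $\Gamma$ is {\em elliptic} if it stabilizes a cube.
\end{Def}

No assumption is made on the dimension, the local finiteness or the number of orbits.

\begin{Thm}\label{main}
{\it Let $\Gamma$ be a countable group acting on a CAT(0) cube complex, and let $B$ be a separable $\Gamma$-$C^*$-algebra.
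\begin{enumerate}
\item[(1)] If $\mu_{\Lambda,B}$ is an isomorphism for every elliptic subgroup $\Lambda$, then so is $\mu_{\Gamma,B}$.
\item[(2)] If $\lambda_{\Lambda,B}$ is a $KK$-equivalence (respectively, an isomorphism on $K$-theory) for every elliptic subgroup $\Lambda$, then so is $\lambda_{\Gamma,B}$.
\item[(3)] If every elliptic subgroup satisfies the strong Baum--Connes conjecture, then so does $\Gamma$.
\end{enumerate}}
\end{Thm}

Since the three properties below pass to subgroups, we obtain the tree theorems in all dimensions.

\begin{Cor}\label{perm}
{\it A countable group acting on a CAT(0) cube complex satisfies the Baum--Connes conjecture with coefficients if and only if all cube stabilizers do. The same is true of $K$-amenability and of the strong Baum--Connes conjecture.}
\end{Cor}

This settles the conjecture for several families of groups. Let $\mathrm{PP}$ be the group of locally projective bijections between cofinite subsets of $\IP^1(\IR)$, two of which are identified if they agree on a cofinite set. It contains the group of interval exchange transformations, and the groups of piecewise linear and of piecewise projective homeomorphisms of the circle with finitely many breakpoints. In particular, it contains the non-amenable groups of N.~Monod \cite{Monod}.

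\begin{Thm}\label{appl}
{\it The strong Baum--Connes conjecture holds for
\begin{enumerate}
\item[(1)] every countable subgroup of $\mathrm{PP}$;
\item[(2)] every group of finite-state automorphisms of polynomial activity of a regular rooted tree.
\end{enumerate}
Hence these groups are $K$-amenable and satisfy the Baum--Connes conjecture with coefficients.}
\end{Thm}

In particular, the torsion-free groups among them satisfy the Kadison--Kaplansky conjecture. Earlier results cover those subgroups that are known to be amenable or a-T-menable. Examples are Thompson's groups \cite{Farley}, interval exchange groups of rational rank at most two \cite{JMMS}, and automata groups of at most quadratic activity \cite{JNS,AAV}. Our proof does not decide whether the groups in Theorem \ref{appl} are a-T-menable.

The plane Cremona group contains $\mathrm{SL}_3(\mathbb{Z})$, and here we obtain a reduction to the linear case.

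\begin{Thm}\label{cremona}
{\it Let $k$ be an algebraically closed field. A countable subgroup $\Gamma$ of $\mathrm{Bir}(\IP^2_k)$ satisfies the Baum--Connes conjecture with coefficients if and only if $\Gamma\cap f\,\PGL_3(k)f^{-1}$ does for every $f\in\mathrm{Bir}(\IP^2_k)$.}
\end{Thm}

The proof of Theorem \ref{main} follows the scheme of \cite{GLWZ}, but needs different coefficients. The algebra of Higson, Kasparov and Trout \cite{HKT} has only an asymptotic Dirac morphism. In \cite{GLWZ}, property A of the fibres makes this morphism continuous for the reduced norm. We have arbitrary stabilizers, and $\Gamma$ need not be exact. We therefore use an infinite tensor product of Toeplitz algebras, with one factor for each half-space, and work in $KK^\Gamma$ throughout. Toeplitz extensions were used for trees in \cite{Pimsner}. Filtrations of tensor products like ours appear in the work of M.~Izumi \cite{Izumi} and in \cite{CEKN}. The slowly growing weights in the Bott element are an idea from \cite{HK}.

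Section 2 collects what we need about commensurating actions and equivariant $KK$-theory. Section 3 introduces the coefficient algebra and cuts it into pieces induced from elliptic subgroups. Section 4 constructs the Bott and Dirac elements and proves Theorem \ref{main}. The applications are in Section 5.

In dimension two, the discontinuities of a piecewise isometry give measured walls rather than a cube complex, and our method does not apply.

\medskip
{\bf Problem:} Does every countable group of polygon exchange transformations satisfy the Baum--Connes conjecture with coefficients?

\section{Preliminaries}

It is convenient to replace cube complexes by commensurated subsets; see \cite{CorFW} for background. ``Almost all'' means all but finitely many.

\begin{Def}
Let $\Gamma$ act on a set $\Omega$. Two subsets are {\em commensurate} if their symmetric difference is finite. A subset $A$ is {\em commensurated} if $gA$ is commensurate with $A$ for all $g\in\Gamma$. A subgroup {\em transfixes} $A$ if it preserves some subset commensurate with $A$.
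\end{Def}

\begin{Lem}\label{walls}
{\it Let a countable group $\Gamma$ act on a CAT(0) cube complex. There is a countably infinite $\Gamma$-set with a commensurated subset $A$ such that every subgroup transfixing $A$ is elliptic.}
\end{Lem}

\begin{proof}
Let $\Omega$ be the set of half-spaces, and $A$ the set of those containing a fixed vertex $o$. Then $|A\triangle gA|=2d(o,go)$, where $d$ is the combinatorial distance. If $\Lambda$ preserves $A'$, then $|A\triangle gA|\le2|A\triangle A'|$ for $g\in\Lambda$. So a transfixing subgroup has a bounded orbit. By Gerasimov's theorem \cite{Ger}, which holds in any dimension, it stabilizes a cube.

The set $\Omega_0=\Gamma\cdot\bigcup_g(A\triangle gA)$ is countable and $A\setminus\Omega_0$ is invariant. Hence a subgroup transfixing $A\cap\Omega_0$ transfixes $A$. Replace $\Omega$ by $\Omega_0$, and add countably many fixed points.
\end{proof}

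\begin{Exa}\label{cube}
Conversely, let $A$ be a commensurated subset of any $\Gamma$-set. The subsets commensurate with $A$ are the vertices of a CAT(0) cube complex. Its cubes are the families $\{A'\cup S':S'\subset S\}$, with $S$ finite and disjoint from $A'$. The stabilizer of this cube preserves $A'$, so every elliptic subgroup transfixes $A$.
\end{Exa}

Next we recall the framework of R.~Meyer and R.~Nest \cite{MN}. The Kasparov category $KK^\Gamma$ of separable $\Gamma$-$C^*$-algebras is triangulated. A {\em localizing subcategory} is a triangulated subcategory closed under isomorphism and countable direct sums; it is then closed under retracts. Induction, restriction, tensor product with a fixed algebra and both crossed products are triangulated functors that preserve direct sums. All tensor products below are minimal. We abbreviate ``completely positive contractive'' to c.p.c.

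\begin{Lem}[{\cite[Sections 2.3 and 2.4]{MN}}]\label{tri}
{\it (1) An extension of $\Gamma$-$C^*$-algebras with an equivariant c.p.c.\ section defines an exact triangle.

(2) Let $P$ be the closure of an increasing union of invariant ideals $I_k$. Suppose that there are equivariant c.p.c.\ maps $P\to I_k$ converging pointwise to the identity. Then $P$ is the homotopy colimit of the $I_k$. In particular, $P$ belongs to every localizing subcategory containing all $I_k$. If all inclusions $I_{k-1}\to I_k$ are $KK^\Gamma$-equivalences, so is $I_0\to P$.}
\end{Lem}

The group $\Gamma$ satisfies the {\em strong Baum--Connes conjecture} if $\IC$ belongs to the localizing subcategory generated by the algebras induced from finite subgroups. Equivalently, $\Gamma$ has a $\gamma$-element equal to $1$. We shall use the following known facts about countable groups.

\begin{Thm}\label{known}\leavevmode
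{\it
\begin{enumerate}
\item[(1)] The strong conjecture holds for a-T-menable groups, and passes to subgroups and increasing unions \cite{HK}, \cite[Sections 8 and 10]{MN}. $K$-amenability and the conjecture with coefficients pass to subgroups \cite{Cuntz83,CE}.
\item[(2)] Let $\pi:\Gamma\to Q$ be surjective. If $Q$, and $\pi^{-1}(F)$ for every finite subgroup $F\subset Q$, satisfy the conjecture with coefficients, then so does $\Gamma$ \cite{CE}.
\item[(3)] The class of a-T-menable groups contains the amenable groups, the discrete subgroups of $\mathrm{O}(1,r)$, and the countable subgroups of $\mathrm{GL}_2(k)$ for any field $k$. It is closed under subgroups, finite products and finite-index overgroups, and is insensitive to finite normal subgroups \cite{CCJJV,GHW}.
\end{enumerate}}
\end{Thm}

By (3), countable subgroups of $\PGL_2(k)$ are a-T-menable, since $\PGL_2(\bar k)=\mathrm{SL}_2(\bar k)/\{\pm1\}$.

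\section{The twisted coefficient algebra}

In Sections 3 and 4, $\Omega$ is a countably infinite $\Gamma$-set, $A\subset\Omega$ is commensurated, and $a:\Omega\to\{0,1\}$ is the indicator function of $A$. The letter $S$ denotes a finite subset of $\Omega$. Let $\L$ be the localizing subcategory of $KK^\Gamma$ generated by the algebras $C_0(\Gamma/\Lambda)$, where $\Lambda$ transfixes $A$.

\begin{Def}
A {\em pointed algebra} is a separable nuclear $C^*$-algebra $R$ with two non-zero projections $p_0,p_1$. For $\Omega'\subset\Omega$, put
$$R_{\Omega'}=\varinjlim_{S\subset\Omega'}R^{\otimes S},$$
where the connecting maps insert $p_{a(\omega)}$ at each new place $\omega$.
\end{Def}

Thus $R_\Omega$ is the closed span of the {\em elementary tensors} $\bigotimes_\omega x_\omega$ with $x_\omega=p_{a(\omega)}$ for almost all $\omega$. Since $A$ is commensurated, $\Gamma$ acts on $R_\Omega$ by permuting the factors. A {\em pointed} homomorphism $\phi$, that is, one preserving $p_0$ and $p_1$, induces an equivariant homomorphism $\phi_\Omega$. We form infinite tensor products of Hilbert spaces and Hilbert modules in the same way, with two distinguished vectors in place of the projections.

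We need three pointed algebras. Represent the Cuntz algebra $\O_2$ unitally on a separable Hilbert space $\H'$, and put
$$\H=L^2[0,2\pi]\otimes\H',\qquad \K=\K(\H),\qquad C=C[0,2\pi]\otimes\O_2\subset\mathcal B(\H).$$
Let $V_s\in C$ be multiplication by $e^{is\theta}$, and $V=V_1$. Fix a unit vector $\delta_0\in\H$ that is constant in $\theta$. The vectors $\delta_j=V^j\delta_0$, $j\in\mathbb Z$, are orthonormal. Let $p_0$ and $p_1$ be the projections onto $\IC\delta_0$ and $\IC\delta_{-1}$. The operator
$$U=(1-p_0)V=V(1-p_1)$$
satisfies $UU^*=1-p_0$ and $U^*U=1-p_1$.

\begin{Def}
Put $D=C^*(1,U)$ and $E=\K+C$. The algebras $D$, $E$ and $\K$ are pointed by $p_0,p_1$. We write $\phi:D\to E$ and $\iota:\K\to E$ for the inclusions, and call $D_\Omega$ the {\em twisted coefficient algebra}.
\end{Def}

Let $\H_0$ and $\H_1$ be the closed spans of $\{\delta_j:j\ge0\}$ and $\{\delta_j:j<0\}$. The operator $U$ is the direct sum of a unilateral shift on $\H_0$, the adjoint of one on $\H_1$, and a unitary. The algebra $C$ contains no non-zero compact operator, because it commutes with $L^\infty[0,2\pi]$. Hence there are extensions
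\begin{equation}\label{ext}
0\to\K(\H_0)\oplus\K(\H_1)\to D\to C(\IT)\to0,\qquad 0\to\K\to E\to C\to0,
\end{equation}
with $p_i\in\K(\H_i)$. One may think of $D$ as an edge: the two ideals are its vertices and the quotient is its interior. The goal of this section is the following theorem.

\begin{Thm}\label{twisted}
{\it (1) The algebra $D_\Omega$ belongs to $\L$.

(2) The inclusion $\iota_\Omega:\K_\Omega\to E_\Omega$ is a $KK^\Gamma$-equivalence.}
\end{Thm}

Both statements come from one filtration. Let $R$ be a unital pointed algebra, $J$ an ideal containing $p_0,p_1$, and $Q=R/J$. Assume that $J$ has an approximate unit of projections $e_0\le e_1\le\cdots$ with $p_0,p_1\le e_0$. Both extensions in (\ref{ext}) are of this kind. For $k\ge0$, put
$$I_k=\overline{\sum_{|S|=k}R^{\otimes S}\otimes J_{\Omega\setminus S}},\qquad L_k=\bigoplus_{|S|=k}Q^{\otimes S}\otimes J_{\Omega\setminus S}.$$
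The $I_k$ are increasing invariant ideals of $R_\Omega$ with dense union, and $I_0=L_0=J_\Omega$.

\begin{Pro}\label{filtration}
{\it (1) For $k\ge1$, there is an extension $0\to I_{k-1}\to I_k\to L_k\to0$ with an equivariant c.p.c.\ section.

(2) There are equivariant c.p.c.\ maps $R_\Omega\to I_k$ converging pointwise to the identity.}
\end{Pro}

We first deduce the theorem from the proposition. For this we need a special case of a result of Izumi \cite{Izumi,CEKN}, and include a proof.

\begin{Lem}\label{O2}
{\it Let a finite group $G$ act on a non-empty finite set $S$. Then $\O_2^{\otimes S}\cong0$ in $KK^G$.}
\end{Lem}

\begin{proof}
We argue by induction on $|G|$. The algebra is a tensor product over the orbits, so we may assume that the action is transitive. The endomorphism $\psi(x)=s_1xs_1^*+s_2xs_2^*$ of $\O_2$ is homotopic to the identity \cite{Cuntz81}. Hence $[\psi^{\otimes S}]=1$ in $KK^G(\O_2^{\otimes S},\O_2^{\otimes S})$.

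On the other hand, $(s_1,s_2)$ identifies the bimodule of $\psi$ with $\IC^2\otimes\O_2$. So $[\psi^{\otimes S}]$ is multiplication by the permutation representation of $G$ on $\{1,2\}^S$. The two constant functions contribute $2$. By transitivity, every other orbit is of the form $G/G'$ with $G'\neq G$. Its contribution factors through $\Ind_{G'}^G\O_2^{\otimes S}$, which is zero by induction. Therefore $1=2$, and the identity morphism vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{twisted}]
(1) Take $R=D$ and $J=\K(\H_0)\oplus\K(\H_1)$. Expanding $J_{\Omega\setminus S}$, and using $p_i\in\K(\H_i)$, we get
$$L_k=\bigoplus_{(S,A')}C(\IT^S)\otimes\K(\H_{S,A'}).$$
Here $|S|=k$, the set $A'\subset\Omega\setminus S$ is commensurate with $A$, and $\H_{S,A'}$ is the infinite tensor product of the spaces $\H_{1_{A'}(\omega)}$, $\omega\notin S$, with respect to $\delta_0$ and $\delta_{-1}$.

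The group permutes the summands. So $L_k$ is a countable direct sum of algebras
$$\Ind_\Lambda^\Gamma\big(C(\IT^S)\otimes\K(\H_{S,A'})\big),$$
where $\Lambda$ is the stabilizer of $(S,A')$. This subgroup transfixes $A$. It acts on $\H_{S,A'}$ by unitaries, so the second factor can be dropped by Morita equivalence.

Choose a $\Sym(S)$-equivariant triangulation of $\IT^S$, subdivided so that a permutation preserving a simplex fixes it pointwise. The skeleta give extensions with equivariant c.p.c.\ sections, since sections can be averaged over $\Sym(S)$. Hence $C(\IT^S)$ lies in the triangulated subcategory of $KK^\Lambda$ generated by the algebras $C(\Lambda/\Lambda')$, with $\Lambda'$ of finite index. Inducing to $\Gamma$ gives $L_k\in\L$ for all $k\ge0$. By Proposition \ref{filtration} and Lemma \ref{tri}, all $I_k$ belong to $\L$, and so does $D_\Omega$.

(2) Take $R=E$ and $J=\K$. For $k\ge1$, the algebra $L_k$ is a direct sum of algebras
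$$\Ind_{\Gamma_S}^\Gamma\big(C[0,2\pi]^{\otimes S}\otimes\O_2^{\otimes S}\otimes\K_{\Omega\setminus S}\big),$$
where $\Gamma_S$ is the stabilizer of $S$. It acts on $\O_2^{\otimes S}$ through $\Sym(S)$, so $L_k\cong0$ in $KK^\Gamma$ by Lemma \ref{O2}. Now apply Proposition \ref{filtration} and Lemma \ref{tri} again.
\end{proof}

\begin{proof}[Proof of Proposition \ref{filtration}]
(1) For a finite set $S'$, nuclearity identifies the $k$-th subquotient of the corresponding filtration of $R^{\otimes S'}$ with
$$\bigoplus_{S\subset S',\,|S|=k}Q^{\otimes S}\otimes J^{\otimes(S'\setminus S)}.$$
Passing to the limit gives $I_k/I_{k-1}=L_k$. On the ideal $I_S=R^{\otimes S}\otimes J_{\Omega\setminus S}$, the quotient map is the obvious map onto the summand of $L_k$ indexed by $S$.

Choose a c.p.c.\ section $\sigma:Q\to R$, by the Choi--Effros theorem. The maps $\sigma^{\otimes S}\otimes\mathrm{id}$ are sections over the individual summands. Their ranges overlap, so we cut them down before adding them.

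Since $e_np_i=p_i$, the product $f_n^S=\bigotimes_{\omega\notin S}e_n$ is a well-defined multiplier of $R_{\Omega\setminus S}$. As multipliers of $J_{\Omega\setminus S}$, these projections increase strictly to $1$. Put $f_{-1}^S=0$ and
$$\Pi_S=\sum_{n\ge0}\Pi_{S,n},\qquad \Pi_{S,n}=(1-e_n)^{\otimes S}\otimes(f_n^S-f_{n-1}^S).$$
The terms are mutually orthogonal projections, and the sum converges strictly in the multiplier algebra of $I_S$. Its image in the multiplier algebra of $Q^{\otimes S}\otimes J_{\Omega\setminus S}$ is $1$. Therefore
$$\tau_S(x)=\Pi_S\,(\sigma^{\otimes S}\otimes\mathrm{id})(x)\,\Pi_S$$
is again a c.p.c.\ section over the summand indexed by $S$.

Let $S\ne S'$ both have $k$ elements. We claim that $\Pi_{S,n}\Pi_{S',m}=0$ for all $n,m$. By symmetry we may assume $m\le n$. Choose $\omega\in S\setminus S'$. At the place $\omega$, the first projection is dominated by $1-e_n$ and the second by $e_m\le e_n$. This proves the claim.

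So the maps $\tau_S$ have mutually orthogonal ranges, and their sum is a c.p.c.\ section $L_k\to I_k$. It is equivariant, because the same $\sigma$ and $e_n$ are used at every place.

(2) Put $\Theta_k=\sum_{|S|\le k}(1-e_0)^{\otimes S}\otimes f_0^S$. The terms are mutually orthogonal. If an elementary tensor $x$ has entries $p_{a(\omega)}$ outside a finite set $S'$, then only the terms with $S\subset S'$ act non-trivially on it. Hence $\Theta_k$ is an invariant projection in the multiplier algebra of $R_\Omega$, we have $\Theta_kx\in I_k$, and $\Theta_kx=x$ for $k\ge|S'|$. The maps $x\mapsto\Theta_kx\Theta_k$ have the required properties.
\end{proof}

\section{The proof of the main theorem}

We now show that $\IC$ is a retract of $D_\Omega$ in $KK^\Gamma$. The Bott element will be an infinite product of one-dimensional ones.

\begin{Def}
A {\em Bott datum} in a unital pointed algebra $R$ is a pair $(u,z)$ of elements of $R$ with
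$$uu^*=1-p_0,\qquad u^*u=1-zz^*,\qquad z^*z=p_1.$$
\end{Def}

Given a Bott datum, let $\E=R\oplus(1-p_0)R$ be the graded Hilbert $R$-module with even part $R$. Put
$$T_0=\begin{pmatrix}0&1-p_0\\1-p_0&0\end{pmatrix},\quad T_1=\begin{pmatrix}0&u^*\\u&0\end{pmatrix},\quad \xi_0=\begin{pmatrix}p_0\\0\end{pmatrix},\quad \xi_1=\begin{pmatrix}z\\0\end{pmatrix}.$$
For $i=0,1$, the operator $T_i$ is odd and self-adjoint, and
$$\langle\xi_i,\xi_i\rangle=p_i,\qquad T_i^2=1-|\xi_i\rangle\langle\xi_i|,\qquad T_i\xi_i=0.$$

Let $\E_\Omega$ be the Hilbert $R_\Omega$-module spanned by the graded tensors $\widehat\bigotimes_\omega\zeta_\omega$ with $\zeta_\omega=\xi_{a(\omega)}$ for almost all $\omega$. The group $\Gamma$ permutes the factors. The usual signs make sense because the vectors $\xi_i$ are even. Write $T_i^\omega$ for $T_i$ acting at the place $\omega$, and put
$$c_\omega=T^\omega_{a(\omega)},\qquad N_\omega=c_\omega^2.$$
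The operators $c_\omega$ anticommute, and the $N_\omega$ are projections commuting with all of them. An elementary tensor is killed by almost all $N_\omega$. Hence $\E_\Omega$ is the orthogonal direct sum of the ranges of the projections
$$P_S=\prod_{\omega\in S}N_\omega\prod_{\omega\notin S}(1-N_\omega).$$
Each $P_S$ is compact. Indeed, it is the tensor product of an operator on the finitely generated module $\E^{\widehat\otimes S}$ with the rank-one projection defined by $\bigotimes_{\omega\notin S}\xi_{a(\omega)}$.

On the range of $P_S$, the $c_\omega$ with $\omega\in S$ are anticommuting symmetries. So for real numbers $t_\omega$ we have
\begin{equation}\label{cliff}
\Big(\sum_{\omega\in S}t_\omega c_\omega\Big)^2P_S=\Big(\sum_{\omega\in S}t_\omega^2\Big)P_S.
\end{equation}

Choose a proper symmetric length function $|\cdot|$ on $\Gamma$, and representatives $\omega_1,\omega_2,\dots$ of the orbits in $\Omega$. For $\omega\in\Gamma\omega_j$, put
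$$w(\omega)=j+\min\{|g|:g\omega_j=\omega\}.$$
The function $w:\Omega\to[1,\infty)$ is proper, and $|w(g\omega)-w(\omega)|\le|g|$. Write $\|w\|_S=(\sum_{\omega\in S}w(\omega)^2)^{1/2}$. For any $M$, only finitely many sets $S$ satisfy $\|w\|_S^2\le M|S|$. Indeed, at least half of such a set lies in the finite set $\{w^2\le2M\}$, which bounds $|S|$ and then bounds $w$ on $S$. In other words,
\begin{equation}\label{slow}
|S|^{1/2}/\|w\|_S\to0\quad\text{as $S$ runs through the non-empty finite subsets of }\Omega.
\end{equation}
Define an odd self-adjoint operator $F$ on $\E_\Omega$ by
$$FP_\emptyset=0,\qquad FP_S=\frac1{\|w\|_S}\sum_{\omega\in S}w(\omega)c_\omega P_S\quad(S\ne\emptyset).$$

\begin{Lem}\label{bott}
{\it The pair $(\E_\Omega,F)$ defines a class $\beta(u,z)\in KK^\Gamma(\IC,R_\Omega)$. This class is natural for unital pointed homomorphisms, and depends only on the homotopy class of the Bott datum.}
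\end{Lem}

\begin{proof}
By (\ref{cliff}), $1-F^2=P_\emptyset$, which is compact. Fix $g\in\Gamma$. The operator $gFg^{-1}$ is defined in the same way as $F$, with $a$ and $w$ replaced by $a'=a\circ g^{-1}$ and $w'=w\circ g^{-1}$. The functions $a$ and $a'$ agree outside the finite set $Z=A\triangle gA$. For $S\subset\Omega\setminus Z$, put
$$P_S^Z=\prod_{\omega\in S}N_\omega\prod_{\omega\notin S\cup Z}(1-N_\omega)=\sum_{S'\subset Z}P_{S\cup S'}.$$
These compact projections decompose $\E_\Omega$. They are the same for $a$ and for $a'$, so they commute with both $F$ and $gFg^{-1}$.

We use (\ref{cliff}) together with the inequality $\big\|x/\|x\|-y/\|y\|\big\|\le2\|x-y\|/\|x\|$ for non-zero Euclidean vectors. Let $S\neq\emptyset$. On the range of $P_S^Z$, we get
$$\Big\|F-\sum_{\omega\in S}\frac{w(\omega)}{\|w\|_S}c_\omega\Big\|\le\frac{2\|w\|_Z}{\|w\|_S},\qquad \Big\|gFg^{-1}-\sum_{\omega\in S}\frac{w'(\omega)}{\|w'\|_S}c_\omega\Big\|\le\frac{2\|w'\|_Z}{\|w'\|_S}.$$
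The two sums differ in norm by at most $2|g|\,|S|^{1/2}/\|w\|_S$. All three bounds tend to zero, by (\ref{slow}) for $w$ and for $w'$. Thus $gFg^{-1}-F$ is block diagonal, with compact blocks whose norms tend to zero. So it is compact.

A unital pointed homomorphism carries the module, the operators $T_i$ and the vectors $\xi_i$ of a Bott datum to those of its image. This gives naturality. A homotopy of Bott data is a Bott datum in $C([0,1],R)$, pointed by the constant projections. The evaluation maps $(\mathrm{ev}_s)_\Omega$ form an equivariant homotopy, so naturality gives the last assertion.
\end{proof}

The pair $(U,p_1)$ is a Bott datum in $D$. We define the {\em Bott element} to be
$$\beta=\beta(U,p_1)\in KK^\Gamma(\IC,D_\Omega).$$

Let $\H_\Omega$ be the infinite tensor product of copies of $\H$, with distinguished vectors $\delta_0$ and $\delta_{-1}$. It is a unitary representation of $\Gamma$, and $\K_\Omega=\K(\H_\Omega)$. The conjugate space $\overline{\H_\Omega}$ is an equivariant Morita equivalence, so it defines an invertible class $m\in KK^\Gamma(\IC,\K_\Omega)$. By Theorem \ref{twisted}(2), we may define the {\em Dirac element}
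$$\alpha=m^{-1}\circ[\iota_\Omega]^{-1}\circ[\phi_\Omega]\in KK^\Gamma(D_\Omega,\IC).$$

\begin{Pro}\label{periodicity}
{\it We have $\alpha\circ\beta=1$ in $KK^\Gamma(\IC,\IC)$.}
\end{Pro}

\begin{proof}
We must show that $[\phi_\Omega]\circ\beta=[\iota_\Omega]\circ m$. The pairs
$$(u_s,z_s)=\big((1-p_0)V_s,\;V_s^*p_0V\big),\qquad s\in[0,1],$$
form a norm-continuous path of Bott data in $E$, with $(u_1,z_1)=(U,p_1)$. By Lemma \ref{bott},
$$[\phi_\Omega]\circ\beta=\beta(1-p_0,\,p_0V).$$
For this last datum, $T_0=T_1$. Hence $gc_\omega g^{-1}=c_{g\omega}$ and $gP_Sg^{-1}=P_{gS}$. In particular, the cycle splits equivariantly along $P_\emptyset$.

The summand $P_\emptyset\E_\Omega$ is even and carries the zero operator. It is the infinite tensor product of copies of $p_0E=p_0\K$, with distinguished vectors $p_0$ and $p_0V$. The identification $p_0\K\cong\overline\H$ sends these vectors to $\overline{\delta_0}$ and $\overline{\delta_{-1}}$. So this summand represents $[\iota_\Omega]\circ m$.

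On the complementary summand, let $F'$ be defined like $F$, with all weights equal to $1$. It is a $\Gamma$-invariant odd symmetry. Put $G_t=(1-t)F+tF'$. Two unit vectors with non-negative coordinates have a non-negative inner product, so $G_t^2\ge1/2$ by (\ref{cliff}). Also $G_t$ is $\Gamma$-invariant modulo compact operators. Hence $G_t|G_t|^{-1}$ is an operator homotopy from $F$ to the degenerate cycle given by $F'$, and this summand contributes zero.
\end{proof}

Theorem \ref{twisted}(1) and Proposition \ref{periodicity} together give the following statement, from which the main theorem follows formally.

\begin{Thm}\label{unit}
{\it The algebra $\IC$ belongs to the localizing subcategory of $KK^\Gamma$ generated by the algebras $C_0(\Gamma/\Lambda)$, where $\Lambda$ transfixes $A$.}
\end{Thm}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $(\Omega,A)$ as in Lemma \ref{walls}, so that every transfixing subgroup is elliptic.

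(1) The algebras $P$ for which $\mu_{\Gamma,B\otimes P}$ is an isomorphism form a localizing subcategory, since assembly is a natural transformation of homological functors preserving direct sums \cite{MN}. For $P=C_0(\Gamma/\Lambda)$, the induction isomorphism of \cite{CE} identifies this map with $\mu_{\Lambda,B}$. So the subcategory contains $\L$. By Theorem \ref{unit}, it contains $\IC$.

(2) Argue in the same way with $\lambda_{\Gamma,B\otimes P}$. For $P=C_0(\Gamma/\Lambda)$, Green's imprimitivity theorem for the maximal and reduced crossed products identifies this map with $\lambda_{\Lambda,B}$, up to Morita equivalence.

(3) If $\Lambda$ satisfies the strong conjecture, then $C_0(\Gamma/\Lambda)=\Ind_\Lambda^\Gamma\IC$ lies in the localizing subcategory generated by the algebras induced from finite subgroups of $\Gamma$. By Theorem \ref{unit}, so does $\IC$.
\end{proof}

\section{Applications}

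By Example \ref{cube} and Theorem \ref{main}(3), a countable group satisfies the strong conjecture if it commensurates a set whose transfixing subgroups all satisfy it. We first apply this to $\mathrm{PP}$. The commensurated set and the description of its transfixing subgroups are essentially due to Y.~Cornulier \cite{CorPW}.

\begin{proof}[Proof of Theorem \ref{appl}(1)]
A {\em side} is the germ of a left or right open half-neighbourhood of a point of $\IP^1(\IR)$. The group $\mathrm{PP}$ permutes the sides, and on each side $\sigma$ an element $g$ is given by some $g_\sigma\in\PGL_2(\IR)$.

A {\em junction} is an unordered pair $\{(\sigma,h),(\sigma',h')\}$, where $\sigma\ne\sigma'$ are sides and $h,h'\in\PGL_2(\IR)$ carry them to the two sides of $0$. Junctions are taken modulo simultaneous left multiplication by the stabilizer of $0$. The group acts on them by $(\sigma,h)\mapsto(g\sigma,hg_\sigma^{-1})$. The {\em standard junction} at a point consists of its two sides, with $h=h'$. The set $A$ of standard junctions is commensurated.

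Let a countable subgroup $\Lambda$ preserve a set $A'$ commensurate with $A$. Discard every junction of $A'$ that shares a side with another one. This removes a finite invariant subset, so we may assume that each side occurs at most once. Choose a non-empty finite set $Z\subset\IP^1(\IR)$ such that $A'$ consists of the standard junctions outside $Z$ and of some junctions between sides of points of $Z$.

Glue the components of $\IP^1(\IR)\setminus Z$ along the latter junctions, adding one point for each. This gives a Hausdorff one-manifold $M$ with finitely many components, whose points are the elements of $A'$. The maps $h,h'$ give it a projective structure. In these charts each $g\in\Lambda$ is projective near every point, so $\Lambda$ embeds in $\Aut(M)$.

Let $M_0$ be a component, and consider its developing map.
\begin{itemize}
\item If $M_0$ is an interval, it develops onto a bounded interval in the universal cover of $\IP^1(\IR)$. Its orientation-preserving automorphisms fix the endpoints. They therefore embed in a point stabilizer of $\mathrm{PSL}_2(\IR)$, which is solvable.
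\item If $M_0$ is a circle with non-trivial holonomy, the lifts of its orientation-preserving automorphisms map, with cyclic kernel, to the centralizer of the holonomy in $\mathrm{PSL}_2(\IR)$. This centralizer is abelian, so $\Aut(M_0)$ is solvable.
\item If $M_0$ is a circle with trivial holonomy, it is a finite cover of $\IP^1(\IR)$. Then $\Aut(M_0)$ maps to $\PGL_2(\IR)$ with finite kernel.
\end{itemize}
A finite-index subgroup of $\Lambda$ embeds in the product of the groups $\Aut(M_0)$. By Theorem \ref{known}, $\Lambda$ is a-T-menable and satisfies the strong conjecture.
\end{proof}

We turn to automata. Let $\X$ be a finite alphabet. The {\em sections} of an automorphism $g$ of the tree $\X^*$ are defined by $g(vv')=g(v)\,g|_v(v')$. For $d\ge0$, let $\mathcal P_d$ be the countable group of automorphisms with finitely many distinct sections and
$$\#\{v\in\X^n:g|_v\ne1\}=O(n^d).$$
Let $\mathcal P_{-1}$ be the locally finite group of automorphisms with only finitely many $v$ such that $g|_v\ne1$. The automorphisms of polynomial activity form the group $\bigcup_d\mathcal P_d$.

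Call an infinite ray {\em singular} for $g\in\mathcal P_d$ if no section of $g$ along it lies in $\mathcal P_{d-1}$. By S.~Sidki's description of the cycles of such an automaton \cite{Sidki}, $g$ has only finitely many singular rays, and they are eventually periodic. If it has none, then $g\in\mathcal P_{d-1}$ by K\H{o}nig's lemma. We use the same terms for the action of $\mathcal P_d\wr\Sym(q)$ on the forest of $q$ copies of $\X^*$. The commensurated set below is the set of trivial germ cosets, as in \cite{JNS}.

\begin{proof}[Proof of Theorem \ref{appl}(2)]
We show by induction on $d$ that $\Gamma=\mathcal P_d\wr\Sym(q)$ satisfies the strong conjecture for all $q$. By Theorem \ref{known}(1), this suffices. For $d=-1$ the group is locally finite. Let $d\ge0$.

A {\em chart} at a ray $x=(i;x_1x_2\cdots)$ is a sequence $(h_n)$ in $\mathcal P_d$, defined for large $n$, with $h_{n+1}=h_n|_{x_{n+1}}$. Identify $(h_n)$ with $(h_n')$ if $h_n'\in\mathcal P_{d-1}h_n$ for large $n$. The group acts on charts by
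$$g\cdot\big(x,(h_n)\big)=\big(gx,\,(h_n\,(g|_{(i;x_1\cdots x_n)})^{-1})\big).$$
The {\em standard chart} at $x$ is the constant sequence $1$. An element $g$ sends it to a standard chart exactly when $x$ is not singular for $g$. So the set $A$ of standard charts is commensurated. By the induction hypothesis and Theorem \ref{known}(1), it is enough to embed each finitely generated transfixing subgroup $\Lambda$ in some $\mathcal P_{d-1}\wr\Sym(q')$.

Let $\Lambda$ preserve $A'$. The set $\Sigma$ of rays at which $A'$ does not have exactly one chart is finite and invariant. Outside $\Sigma$, the chart of $A'$ is non-standard at only finitely many rays $x^1,\dots,x^r$; denote these charts by $(h_n^j)$. Choose a level $n$ at which these rays pass through distinct vertices $v_j$, and at which $h_n^j$ has no singular ray other than the tail of $x^j$.

Let $b\in\Gamma$ fix level $n$ pointwise, with section $h_n^j$ at $v_j$ and trivial sections at the other vertices of that level. Then $bA'$ consists of standard charts outside $b\Sigma$. After conjugating by $b$, we may therefore assume that all singular rays of all elements of $\Lambda$ lie in the finite invariant set $\Sigma$. We may also discard the rays of $\Sigma$ that are not eventually periodic.

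Let $\Lambda_0$ be the pointwise stabilizer of $\Sigma$ in $\Lambda$. It has finite index, so it is finitely generated. The sections of each generator along each $x\in\Sigma$ are eventually periodic. Hence there are $k,l\ge1$ such that every $x\in\Sigma$ can be written $v_xy_xy_x\cdots$, where the $v_x$ are distinct vertices of level $k$, the words $y_x$ have length $l$, and
\begin{equation}\label{period}
g|_{v_xy_x}=g|_{v_x}
\end{equation}
for the generators $g$. Both sides of (\ref{period}) are homomorphisms on $\Lambda_0$, so it holds for all $g\in\Lambda_0$.

Let $W$ be the set of vertices of level $k+l$ other than the $v_xy_x$. The group $\Lambda_0$ permutes $W$. Its sections at $W$ have no singular rays, so they lie in $\mathcal P_{d-1}$. This gives a homomorphism
$$\Lambda_0\to\mathcal P_{d-1}\wr\Sym(W).$$
If $g$ is in the kernel, then $h=g|_{v_x}$ is trivial outside the subtree at $y_x$, and $h|_{y_x}=h$ by (\ref{period}). This forces $h=1$, and so $g=1$. Finally, $\Lambda$ embeds in $\Lambda_0\wr\Sym(\Lambda/\Lambda_0)$, and hence in some $\mathcal P_{d-1}\wr\Sym(q')$.
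\end{proof}

\begin{proof}[Proof of Theorem \ref{cremona}]
The condition is necessary by Theorem \ref{known}(1). For the converse we use the blow-up complex of A.~Lonjou and C.~Urech \cite{LU}. It is a CAT(0) cube complex with an action of $\mathrm{Bir}(\IP^2_k)$, in which every cube stabilizer fixes a vertex. The vertex stabilizers are the groups $f\Aut(T)f^{-1}$, where $T$ is a smooth projective surface and $f:T\dashrightarrow\IP^2$ is birational. The case $T\cong\IP^2$ is covered by the hypothesis. By Corollary \ref{perm}, it remains to prove the conjecture with coefficients for a countable subgroup $\Lambda\subset\Aut(T)$ when $T\not\cong\IP^2$.

By the Hodge index theorem, the image of $\Lambda$ in the orthogonal group of $\mathrm{Pic}(T)$ is a discrete subgroup of some $\mathrm{O}(1,r)$, so it is a-T-menable. The preimage of a finite subgroup preserves an ample class. By Theorem \ref{known}(2), we may therefore assume that $\Lambda\subset G(k)$ for a linear algebraic group $G$ acting faithfully on $T$.

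There is a birational morphism from $T$ to a Hirzebruch surface, and the action of the connected group $G^0$ descends to that surface. Hence $G^0$ maps to $\PGL_2\times\PGL_2$ with solvable kernel. So, if $G_1$ is the radical of $G^0$, all simple factors of $G^0/G_1$ are of type $A_1$. By Theorem \ref{known}(3), the image of $\Lambda$ in $G/G_1$ is a-T-menable. The preimages of its finite subgroups are virtually solvable, and Theorem \ref{known}(2) completes the proof.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AAV} G.~Amir, O.~Angel, B.~Vir\'ag, Amenability of quadratic automaton groups, preprint, 2021.
\bibitem{BGH} J.~Brodzki, E.~Guentner, N.~Higson, A differential complex for CAT(0) cubical spaces, Adv. Math. 347 (2019).
\bibitem{BGHN} J.~Brodzki, E.~Guentner, N.~Higson, S.~Nishikawa, On the Baum--Connes conjecture for groups acting on finite dimensional CAT(0) cubical spaces, Int. Math. Res. Not. (2021).
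\bibitem{CE} J.~Chabert, S.~Echterhoff, Permanence properties of the Baum--Connes conjecture, Doc. Math. 6 (2001).
\bibitem{CEKN} S.~Chakraborty, S.~Echterhoff, J.~Kranz, S.~Nishikawa, $K$-theory of noncommutative Bernoulli shifts, Math. Ann. 388 (2024).
\bibitem{CCJJV} P.-A.~Cherix, M.~Cowling, P.~Jolissaint, P.~Julg, A.~Valette, {\em Groups with the Haagerup property}, Birkh\"auser, 2001.
\bibitem{CorFW} Y.~Cornulier, Group actions with commensurated subsets, wallings and cubings, arXiv:1302.5982.
\bibitem{CorPW} Y.~Cornulier, Commensurating actions for groups of piecewise continuous transformations, arXiv:1803.08572.
\bibitem{Cuntz81} J.~Cuntz, $K$-theory for certain $C^*$-algebras, Ann. of Math. 113 (1981).
\bibitem{Cuntz83} J.~Cuntz, $K$-theoretic amenability for discrete groups, J. Reine Angew. Math. 344 (1983).
\bibitem{DWY} J.~Deng, Q.~Wang, G.~Yu, The coarse Baum--Connes conjecture for certain relative expanders, Adv. Math. (2023).
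\bibitem{Farley} D.~Farley, Proper isometric actions of Thompson's groups on Hilbert space, Int. Math. Res. Not. (2003).
\bibitem{Ger} V.~Gerasimov, Fixed-point-free actions on cubings, Siberian Adv. Math. 8 (1998).
\bibitem{GHW} E.~Guentner, N.~Higson, S.~Weinberger, The Novikov conjecture for linear groups, Publ. Math. IH\'ES 101 (2005).
\bibitem{GLWZ} L.~Guo, Z.~Luo, Q.~Wang, Y.~Zhang, $K$-theory of the maximal and reduced Roe algebras of metric spaces with A-by-CE coarse fibrations, arXiv preprint, 2021.
\bibitem{GWY} L.~Guo, H.~Wang, X.~Yao, The $K$-theory of maximal and reduced Roe algebras for Hecke pairs with equivariant coarse embeddings, arXiv:2601.14682.
\bibitem{HK} N.~Higson, G.~Kasparov, $E$-theory and $KK$-theory for groups which act properly and isometrically on Hilbert space, Invent. Math. 144 (2001).
\bibitem{HKT} N.~Higson, G.~Kasparov, J.~Trout, A Bott periodicity theorem for infinite dimensional Euclidean space, Adv. Math. 135 (1998).
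\bibitem{HLS} N.~Higson, V.~Lafforgue, G.~Skandalis, Counterexamples to the Baum--Connes conjecture, Geom. Funct. Anal. 12 (2002).
\bibitem{Izumi} M.~Izumi, The $K$-theory of the flip automorphisms, Adv. Stud. Pure Math. 80 (2019).
\bibitem{JV} P.~Julg, A.~Valette, $K$-theoretic amenability for $\mathrm{SL}_2(\mathbb Q_p)$, and the action on the associated tree, J. Funct. Anal. 58 (1984).
\bibitem{JMMS} K.~Juschenko, N.~Matte Bon, N.~Monod, M.~de la Salle, Extensive amenability and an application to interval exchanges, Ergodic Theory Dynam. Systems 38 (2018).
\bibitem{JNS} K.~Juschenko, V.~Nekrashevych, M.~de la Salle, Extensions of amenable groups by recurrent groupoids, Invent. Math. 206 (2016).
\bibitem{LU} A.~Lonjou, C.~Urech, Actions of Cremona groups on CAT(0) cube complexes, Duke Math. J. 170 (2021).
\bibitem{MN} R.~Meyer, R.~Nest, The Baum--Connes conjecture via localisation of categories, Topology 45 (2006).
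\bibitem{Monod} N.~Monod, Groups of piecewise projective homeomorphisms, Proc. Natl. Acad. Sci. USA 110 (2013).
\bibitem{NR} G.~Niblo, L.~Reeves, Groups acting on CAT(0) cube complexes, Geom. Topol. 1 (1997).
\bibitem{OA} OpenAI, A torsion-free counterexample to reduced Baum--Connes injectivity, and An irrational-trace counterexample to reduced Baum--Connes, preprints, github.com/openai/math, September 2026.
\bibitem{Oyono} H.~Oyono-Oyono, Baum--Connes conjecture and group actions on trees, $K$-Theory 24 (2001).
\bibitem{Pimsner} M.~Pimsner, $KK$-groups of crossed products by groups acting on trees, Invent. Math. 86 (1986).
\bibitem{Sidki} S.~Sidki, Automorphisms of one-rooted trees: growth, circuit structure, and acyclicity, J. Math. Sci. 100 (2000).
\bibitem{SW} J.~\v{S}pakula, R.~Willett, Maximal and reduced Roe algebras of coarsely embeddable spaces, J. Reine Angew. Math. 678 (2013).
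\bibitem{Tu} J.-L.~Tu, The Baum--Connes conjecture and discrete group actions on trees, $K$-Theory 17 (1999).
\bibitem{Yu} G.~Yu, The coarse Baum--Connes conjecture for spaces which admit a uniform embedding into Hilbert space, Invent. Math. 139 (2000).
\end{thebibliography}

\end{document}
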